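\documentclass{amsproc}
\usepackage{amssymb,mathtools}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\HH}{\mathcal H}\newcommand{\F}{\mathcal F}
\renewcommand{\O}{\mathcal O}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\p}{\mathfrak p}
\newcommand{\rr}{\mathfrak r}\newcommand{\dif}{\mathfrak d}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Cl}{Cl}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{The Kodaira dimension of every Hilbert modular threefold of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Kodaira dimension of the Hilbert modular threefold of level one
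for every totally real cubic field and every genus. Exactly eight of these
threefolds are not of general type: five have Kodaira dimension $-\infty$, and
the values $0$, $1$, $2$ occur once each. The main tool is the expansion of a
Hilbert modular form along a modular curve, which gives relations among the
conditions imposed at the cusps.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a totally real cubic field with ring of integers $\O$, different
$\dif$, discriminant $D$, class number $h$ and regulator $R_K$. For a fractional
ideal $A$, consider the matrices
$\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}$ with $a,d\in\O$, $b\in A^{-1}$,
$c\in A$. Those of determinant $1$ define a subgroup $\Gamma_A$ of $\PGL_2(K)$,
and those whose determinant is a totally positive unit define $\hat\Gamma_A$.
The quotients of $\HH^3$ by these groups are the Hilbert modular threefolds
$H_{K;A}$ and $\hat H_{K;A}$. They depend only on the genus of $A$, that is, on
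its class in $\Cl^+/2\Cl^+$. We write $\kappa$ for the Kodaira dimension and
$p_g$ for the geometric genus of a smooth projective model.

The small fields that occur below are determined by their discriminants and have
$h=1$. When there are two genera, $D^+$ denotes the principal one and $D^-$ the
other.

\subsection{Previous results}
Kn\"oller \cite{kn} counted the conditions under which a modular form is
pluricanonical and used them to find threefolds of general type. Thomas,
Vasquez and Grundman developed this method; see \cite{tv,gr2}. Tsuyumine
\cite{ts} gave a criterion in terms of $\zeta_K(2)$ and $hR_K$, which Grundman
\cite{gr1} verified for $D>2.77\cdot10^8$. The strongest result for small fields
is due to Logan.

\begin{thm}[\cite{lo}]\label{logan}
Suppose that $p_g(H_{K;\O})\le1$. Then $H_{K;A}$ is of general type, except
possibly in the cases
\[49,\ 81,\ 148,\ 169,\ 229^\pm,\ 257^+,\ 316,\ 321,\ 361,\ 404,\ 469,\ 697^+,\ 788^+.\]
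\end{thm}

One also has $\kappa\ge0$ for $229^-$ and $404$, and $\kappa\ge1$ for $469$,
$697^+$ and $788^+$ \cite{lo,gr2}. Logan states as a hypothesis that $p_g>1$
implies general type. He reports that Elkies and Harris, in unpublished work,
proved unirationality for $D=49,81$; he knows of no other upper bound for
$\kappa$.

\subsection{Summary of results}
We settle all the cases left open, with no assumption on $p_g$.

\begin{thm}\label{main}
Let $K$ be any totally real cubic field and $A$ any fractional ideal. Then
$H_{K;A}$ and $\hat H_{K;A}$ have the same Kodaira dimension, given by
\[
\begin{array}{c|l}
\kappa&\text{cases}\\\hline
-\infty&49,\ 81,\ 148,\ 229^+,\ 257^+\\
0&169\\
1&316\\
2&229^-\\
3&\text{all others.}
\end{array}
\]
In particular, both are of general type whenever $D>316$.
\end{thm}

This is the analogue for threefolds of the classification of Hilbert modular
surfaces by Hirzebruch, Van de Ven and Zagier \cite[Chapter VII]{vdg}. It follows
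from Theorem~\ref{logan} and Propositions \ref{six}, \ref{large},
\ref{uniruled}, \ref{169}, \ref{229} and \ref{316}.

\subsection{Method}
A form that vanishes to high order at the cusp must vanish to high order along
certain modular curves. Its lowest Fourier coefficients then form a Laurent
polynomial with a singular point of high multiplicity. This shows that
Kn\"oller's conditions are dependent, which gives lower bounds for the
plurigenera. It also gives upper bounds, because the polynomial has a small
Newton polygon.

The use of modular curves in this way goes back to Hirzebruch's work on surfaces
\cite{vdg}; see \cite{bp} for the related Sturm bounds. Lemma~\ref{coords} is a
version of the Taylor expansions of Eichler and Zagier \cite[\S3]{ez}. Our
polygons belong to the convex hull model of the cusp, used for $D=49$ by Borisov
and Gunnells \cite{bg}. Section~\ref{sec:large} refines Tsuyumine's estimate.

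We rely on the following computations: Theorem~\ref{logan} and the constants
tabulated in \cite{lo}, the class numbers in \cite{et}, and the numerical
integrals in Section~\ref{sec:large}. Everything else can be checked by hand.

\section{Defects and leading terms}
Let $M_{2q}$ and $S_{2q}$ be the spaces of modular forms and cusp forms of
parallel weight $2q$, and put $e(t)=e^{2\pi it}$. At a cusp with translation
lattice $M$, a form has an expansion $f=\sum a(x)e(\tr xz)$ over the dual lattice
$\hat M$. For $m$ in the set $M_+$ of totally positive elements of $M$, and for
$x\gg0$ or $x=0$, put
\[v(m)=\min\{\tr xm:a(x)\ne0\},\qquad \ell(x)=\min_{m\in M_+}\tr xm.\]
For primitive $m$, the order of $f\,(dz)^q$ along the corresponding toroidal
boundary divisor is $v(m)-q$. Let $\F_n\subset M_{2q}$ consist of the forms with
$a(x)=0$ whenever $\ell(x)<n$, at every cusp.

\begin{thm}[{\cite[Satz 2.0, Satz 2.4]{kn}}]
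The $q$-canonical forms lie in $\F_q$. If $D>81$ they are all of $\F_q$.
\end{thm}

This applies to $\hat\Gamma_A$ as well. Indeed, for $D>81$ its elliptic elements
have order $2$ or $3$, since order $4$ or $6$ would make $(2)$ or $(3)$ a square;
so the quotient singularities are canonical. The canonical ring of
$\hat H_{K;A}$ is therefore the ring of invariants of a finite group in that of
$H_{K;A}$, and the two Kodaira dimensions agree. For $D\le81$ the two groups are
equal.

For $\Gamma_A$ we have $\dim M_{2q}=c_1q^3+O(q^2)$, where $c_1=-2\zeta_K(-1)$.
The number of conditions defining $\F_q$ is $c_2q^3+O(q^2)$, where $c_2$ is the
sum over the cusps of the volume of $\{x\gg0:\ell(x)<1\}/\O^{\times2}$ divided by
the covolume of $\hat M$. For $\hat\Gamma_A$, both constants are divided by
$\iota=[\O_+^\times:\O^{\times2}]$. If $D>81$ and $\Gamma_\O$ has $a_2$ elliptic
points of order $2$, Shimizu's formula \cite{sh} gives
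\begin{equation}\label{S4}
\dim S_4(\Gamma_\O)=\tfrac{27}8c_1+\tfrac1{16}a_2>\tfrac{27}8c_1 .
\end{equation}

\emph{Except in Section~\ref{sec:large}, we now assume that $h=1$ and use
$\hat\Gamma_A$.} Then $v(m)$ depends only on the integral ideal $\fa=mA$, and we
also write it as $v(\fa)$. The function $f_\fa(z)=f(mz)$ is a form for
$\hat\Gamma_\fa$; we call it $f$ \emph{in the model $\fa$}. Given a basis
$1,\lambda,\mu$ of $\fa^{-1}$, write
\[f_\fa(\tau+u\lambda+w\mu)=\sum_NQ^N\phi_N(U,W),\qquad Q=e(\tau),\ U=e(u),\ W=e(w).\]
The Laurent polynomial $\phi_N$ is the sum of the terms
$a(x)U^{\tr x\lambda}W^{\tr x\mu}$ with $\tr x=N$. The \emph{leading term} is
$\phi=\phi_{v(\fa)}$. We write $\mult\phi$ for its multiplicity at $(1,1)$, and we
put $\xi=W-1$, $\eta=U-1$.

We use two facts about Laurent polynomials. First, if $\phi=\xi^b\psi$ with
$\xi\nmid\psi$, then $\psi(U,1)$ vanishes at $U=1$ to order at most the
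\emph{width} of $\psi$, by which we mean the difference of its extreme exponents
of $U$. Second, if $\phi$ and $\chi$ are coprime, Bernstein's theorem bounds
$\mult\phi\cdot\mult\chi$ by the mixed area of their Newton polygons. Suppose
that the inward normals to the primitive edges of the polygon of $\chi$ are the
classes modulo $\Z$ of $m_1,\dots,m_l\in(\fa^{-1})_+$. Then $\sum m_i=c$ is an
integer, and for the leading term this bound reads
\begin{equation}\label{bern}
\mult\phi\cdot\mult\chi\le c\,v(\fa)-\sum v(m_i).
\end{equation}

\section{Expansions along modular curves}
In this section $f\ne0$ may have any even weight $(k_1,k_2,k_3)$, and
$6q=k_1+k_2+k_3$. Among the monomials $w^Au^B$ that occur in
$f(\tau+u\lambda+w\mu)$, let $\mult f$ be the least value of $A+B$ and $d$ the
least value of $2A+B$. The number $d$ depends only on $f$ and the line spanned by
$\lambda$ in $K/\Q$.

\begin{lem}\label{coords}
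Suppose that $f$ is modular under a subgroup $G$ of finite index in $\SL_2(\Z)$,
acting diagonally. Put $P=\frac{\pi i}6E_2(\tau)$ and
$y=\tilde u\lambda+\tilde w\mu$, and write
\[F=\prod_i(1+Py_i)^{-k_i}\,f\Bigl(\tau+\frac y{1+Py}\Bigr)=\sum F_{A,B}(\tau)\tilde w^A\tilde u^B.\]
Then $F_{A,B}$ is a modular form of weight $6q+2(A+B)$ for $G$. At each cusp of
$G$ its order is at least that of the Fourier expansion of $f$. The numbers
$\mult f$ and $d$ are the same for $F$ as for $f$, and the terms of $f$ with
$2A+B=d$ add up to
\begin{equation}\label{init}
u^d\sum_AF_{A,d-2A}\,(cE_2+w/u^2)^A
\end{equation}
for a constant $c\ne0$.
\end{lem}

\begin{proof}
Let $\gamma\in\SL_2(\Z)$ have lower row $(c',d')$ and put $J=c'\tau+d'$. Under
$\gamma$, both $1/(z_i-\tau)$ and $P$ transform by $X\mapsto J^2X+c'J$. Their
difference $1/y_i$ is thus multiplied by $J^2$, and
$F(\gamma\tau,y/J^2)=J^{6q}F(\tau,y)$ for $\gamma\in G$. The construction commutes
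with $\SL_2(\Z)$, which gives the claim at the cusps. Finally,
$y/(1+Py)=y-P\tilde u^2\lambda^2+\cdots$, where the omitted terms have $2A+B\ge3$,
and the coefficient of $\mu$ in $\lambda^2$ is nonzero because $\lambda$
generates $K$.
\end{proof}

If $\fa\fb=(N)$, then $f_\fa$ is modular under $\Gamma_0(N)$, and
$z\mapsto-1/Nz$ transforms it into a multiple of $f_\fb$. So $f_\fa$ and $f_\fb$
have the same $\mult$ and the same $d$, and the $F_{A,B}$ have order at least
$v(\fa)$ at $\infty$ and at least $v(\fb)$ at $0$. The valence formula and the
vanishing of $S_{14}(\SL_2(\Z))$ give the following.

\begin{cor}\label{first}
\begin{enumerate}
\item $\mult f_\O\ge6v(\O)-3q$.
\item If $\fa\fb=(2)$, then $\mult f_\fa\ge2v(\fa)+2v(\fb)-3q$.
\item If $f\in S_4(\hat\Gamma_\O)$ and $\tr\lambda=0$, then
$\sum_{\tr x=1}a(x)\tr x\lambda=0$.
\end{enumerate}
\end{cor}

We need two refinements. Recall that the ring of modular forms for $\Gamma_0(2)$
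is $\C[e_2,\Delta_\infty]$, where $e_2=1+24Q+\cdots$ has weight $2$ and
$\Delta_\infty=Q+\cdots$ has weight $4$ and vanishes only at $\infty$. Let
$\Delta_0$ be a form of weight $4$ vanishing only at $0$.

\begin{prop}\label{second}
Let $n\le v(\fa)$. For each nonzero $\phi_{n+k}$ write
$\phi_{n+k}=\xi^{b_k}\psi_k$ with $\xi\nmid\psi_k$, and let $\beta_k$ be the width
of $\psi_k$.
\begin{enumerate}
\item If $\fa=\O$ and $k$ minimizes $8k+3b_k$, then $\beta_k\ge6n-3q+4k-b_k/2$.
\item If $\fa\fb=(2)$, $n\le v(\fb)$, and $k$ minimizes $2k+b_k$, then
\[4n-3q+2k+b_k\le d\le2b_k+\beta_k.\]
\end{enumerate}
\end{prop}

\begin{proof}
The inequality $d\le2b_k+\beta_k$ is clear for all $k$. Put $t=w/cu^2$ and
$X=E_2+t$.

(1) Let $j=6n-3q$. The expression \eqref{init} equals $u^d\Delta^n\Phi$, where
$\Phi\in\C[X,E_4,E_6]$ is nonzero of weight $2(d-j)$. Let $\nu$ be the monomial
valuation on $\C[[Q,t]]$ with $\nu(Q)=8$ and $\nu(t)=3$. Then
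$\nu(\Phi)\ge8k+3b_k$. Put
\[G_4=X^2-E_4,\qquad G_6=X^3-3XE_4+2E_6,\qquad G_8=4XG_6-3G_4^2.\]
Their initial terms are $2t$, $3t^2$ and $-6912Q$, so $\nu(G_i)\le i$. The products
$X^iG_4^\epsilon G_6^lG_8^m$ with $\epsilon\in\{0,1\}$ are a basis of
$\C[X,E_4,E_6]$, and those of a given weight have distinct initial monomials.
Hence $\nu(\Phi)\le2(d-j)$. This gives $8k+3b_k\le2(2b_k+\beta_k-j)$, as claimed.

(2) Let $j=4n-3q$. Now \eqref{init} equals $u^d(\Delta_\infty\Delta_0)^n\Phi$,
where $\Phi$ is a polynomial of weight $2(d-j)$ in $e_2$, $X-e_2$ and
$\Delta_\infty$. For $\nu(Q)=2$ and $\nu(t)=1$, these have initial terms $1$, $t$
and $Q$. So $2k+b_k\le\nu(\Phi)\le d-j$.
\end{proof}

\begin{lem}\label{subst}
Let $\fa\fb=(2)$. There is a constant $c$ with the following property. Expand
$f_\fa$ in $Q$, $\xi'=\xi-cQ\eta^2$ and $\eta$, and order the monomials
$Q^N\xi'^A\eta^B$ lexicographically by $(N+2A,N,B)$. Then the least monomial that
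occurs satisfies $A+B\ge2N+2v(\fb)-3q$.
\end{lem}

\begin{proof}
Put $j=2v(\fa)+2v(\fb)-3q$, and write $\tilde Q$ for the variable $e(\tau)$ in
$F$. By Lemma~\ref{coords}, $F/\Delta_\infty^{v(\fa)}\Delta_0^{v(\fb)}$ is a sum of
multiples of the terms
\[\tilde u^{\,j}L^A(e_2\tilde u)^i(\Delta_\infty\tilde u^2)^k,\qquad A\le j+i+2k,\]
with $L=\tilde w/\tilde u$. This remains true for
$L=\tilde w/\tilde u-g_0(e_2\tilde u)-\Delta_\infty\tilde u^2g_1(e_2\tilde u)$, for
any power series $g_0,g_1$ with $g_0(0)=0$.

The surface $\xi'=0$ has an equation
$\tilde w=h_0(\tilde u)+\tilde Qh_1(\tilde u)+O(\tilde Q^2)$ with $h_0$ and $h_1$
divisible by $\tilde u^2$. Changing $c$ leaves $h_0$ fixed and changes the
coefficient of $\tilde u^2$ in $h_1$ arbitrarily. So we can choose $g_0$, then
$c$, then $g_1$, so that $\tilde uL$ is a unit times $\xi'$ modulo $Q^2$. The term
displayed above then has least monomial $Q^k\xi'^A\eta^{j+i+2k-A}$. These monomials
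are distinct, and $f_\fa$ is a unit times $F$. The claim follows.
\end{proof}

\section{Threefolds of general type}
When $\O=\Z[\alpha]$, we identify $x\in\dif^{-1}$ with the integer vector
$(N,s,t)=(\tr x,\tr x\alpha,\tr x\alpha^2)$. An element of trace $1$ is totally
positive exactly when $(s,t)$ is interior to the triangle with vertices
$(\alpha_i,\alpha_i^2)$.

\subsection{Six fields of small discriminant}
\begin{prop}\label{six}
The cases $321$, $361$, $404$, $469$, $697^+$ and $788^+$ are of general type.
\end{prop}

\begin{proof}
The table gives a polynomial for $\alpha$, four totally positive elements of trace
$1$, and the value of $c_1-c_2$ from \cite{lo}.
\[
\begin{array}{c|l|l|c}
321&x^3-x^2-4x+1&(0,1),(0,4),(-1,2),(2,5)&-2/3\\
361&x^3-2x^2-5x-1&(0,1),(0,4),(-1,2),(2,8)&-5/12\\
404&x^3-x^2-5x-1&(0,1),(0,4),(-1,2),(2,6)&-23/36\\
469&x^3-x^2-5x+4&(0,2),(0,5),(-1,4),(2,5)&-1/12\\
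697&x^3-7x-5&(0,3),(0,6),(-1,2),(2,7)&-1/4\\
788&x^3-x^2-7x-3&(0,2),(0,5),(-1,2),(2,8)&-1/12
\end{array}
\]
Let $P$ be the convex hull of the four points. For $m\in\O_+$ we have
$\tr xm\ge1$ on $P$, with strict inequality in the interior unless $m=1$. So a
lattice point in the interior of $nP$ has $\ell(x)=n$, and it is the only point of
trace $n$ in its orbit under $\O_+^\times$.

The space $\F_n/\F_{n+1}$ embeds in the space of functions on the orbits with
$\ell(x)=n$. By Corollary~\ref{first}(1), its image satisfies
$\sum_{\tr x=n}a(x)p(s,t)=0$ for every polynomial $p$ of degree less than $6n-3q$.

Now $P$ has a vertical chord of length $3$ and horizontal width $3$. By convexity,
the $r$th longest column of interior lattice points of $nP$ has at least
$3n-r-O(1)$ points. A polynomial of degree less than $3n-O(1)$ that vanishes on
all of these is zero, as we see by dividing out the columns one at a time (compare
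\cite{du}). For $q/2\le n<q$ we have $6n-3q<3n$, so we obtain
$\frac12(6n-3q)^2-O(q)$ independent relations. Summing over $n$ gives
\[\dim\F_q\ge\Bigl(\frac{c_1-c_2}\iota+\frac34\Bigr)q^3-O(q^2).\]
The coefficient is positive in every row.
\end{proof}

\subsection{Fields with geometric genus greater than $1$}\label{sec:large}
Here $h$ is arbitrary, we use $\Gamma_A$, and $g=|\Cl^+/2\Cl^+|$ is the number of
genera. Let $\E$ denote the mean over the triangle $y_1+y_2+y_3=1$, $y_i>0$, and
put $p=y_1y_2y_3$. Define
\begin{gather*}
\gamma(y)=e^{-y}\Bigl(1+y+\frac{y^2}2+\frac{y^3}{2y+6}\Bigr),\\
\Pi_n(D)=\E\,\gamma\Bigl(\pi\Bigl(\frac{n^2}{Dp}\Bigr)^{1/3}\Bigr),\qquad
w_n=\E\max\Bigl(0,1-\frac n{8\pi^3p}\Bigr).
\end{gather*}
Since $\gamma$ is decreasing, $\Pi_n(D)$ increases with $D$. Since $p\le1/27$, we
have $w_n=0$ for $n\ge10$.

\begin{lem}\label{hecke}
For every genus,
\[\frac{6(c_1-c_2)}{g\sqrt D}\ge\sum_\fa\frac1n\Bigl(\frac D{641g}\cdot\frac{\Pi_n(D)}n-w_n\Bigr),\]
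where $\fa$ runs over the nonzero integral ideals and $n=N\fa$.
\end{lem}

\begin{proof}
At a cusp with lattice $M$, the points with $N(x)N(M)\le1/8\pi^3$ contribute at
most $4R_K\sqrt D/8\pi^3$ to $c_2$. For any other point with $\ell(x)<1$ there is
an $m\in M_+$ such that $y=xm$ satisfies $\tr y<1$ and $N(y)>n/8\pi^3$, where $n$ is
the norm of $\fa=mM^{-1}$. For a given $m$, these points contribute at most
$\sqrt D\,w_n/6n$.

The lattices of the cusps are $I^2A^{-1}$ for $I\in\Cl$. An ideal $\fa$ arises from
at most $g/\iota$ of them, and each time from $\iota$ classes of $m$ modulo
$\O^{\times2}$. Thus
\[\frac{c_2}{\sqrt D}\le\frac{hR_K}{2\pi^3}+\frac g6\sum_\fa\frac{w_n}n.\]

The function $k(x)=\frac13\E\bigl[p^{-1}\exp(-\pi(x^2/p)^{1/3})\bigr]$ has Mellin
transform $\pi^{-3s/2}\Gamma(s/2)^3$. Hecke's formula for the completed zeta
function $\Lambda(s)=D^{s/2}\pi^{-3s/2}\Gamma(s/2)^3\zeta_K(s)$ is
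\[\Lambda(s)=\frac{4hR_K}{s(s-1)}+\sum_\fa\int_1^\infty k\Bigl(\frac{nt}{\sqrt D}\Bigr)(t^s+t^{1-s})\frac{dt}t.\]
We have $\Lambda(2)=\Lambda(-1)=4\pi^3c_1/\sqrt D$. Substitute $t=r^{3/2}$, and note
that $r^{-5/2}\ge e^{-3(r-1)}$ implies
$\int_1^\infty e^{-yr}(r^2+r^{-5/2})\,dr\ge2\gamma(y)/y^3$. We find
\[\frac{c_1}{\sqrt D}\ge\frac{hR_K}{2\pi^3}+\frac D{4\pi^6}\sum_\fa\frac{\Pi_n(D)}{n^2}.\]
On subtracting, the terms in $hR_K$ cancel. It remains to note that
$2\pi^6/3<641$.
\end{proof}

\begin{prop}\label{large}
If $D\ge1300$ or $D=961$, then $H_{K;A}$ is of general type for every $A$. This
includes all fields with $p_g>1$.
\end{prop}

\begin{proof}
The last statement follows from the list of fields with $p_g\le1$ in \cite{gl,lo}.
Numerical integration gives the following bounds, rounded in the safe direction.
The last row bounds the number of ideals of norm $n$.
\[
\begin{array}{c|ccccccccc}
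n&1&2&3&4&5&6&7&8&9\\\hline
\Pi_n(1300)\ge&.88&.73&.60&.48&.39&.32&.25&.20&.15\\
w_n\le&.60&.405&.27&.175&.107&.06&.03&.01&.001\\
d_3(n)&1&3&3&6&3&9&3&10&6
\end{array}
\]
(The variable $-\log27p$ has density
$\frac{4\pi}{9\sqrt3}e^{-x}\,{}_2F_1(\frac13,\frac23;1;1-e^{-x})$, so these are
one-dimensional integrals.)

Suppose that $D\ge\max(1300,641g)$. In Lemma~\ref{hecke} the unit ideal
contributes at least $.28$. The ideals with $2\le n\le6$ together contribute at
least $-.25$, and the others contribute positively. So $c_1>c_2$.

For $D=961$ we have $g=1$, and $\Pi_n(961)\ge\Pi_{n+1}(1300)$ for $n\le6$. The unit
ideal then contributes at least $.48$ and the others together at least $-.12$. The
field $D=1957$ has $g=2$ \cite{lo}, so it is covered by the previous paragraph.

It remains to show that $641g\le D$ for all other $D\ge1300$. Let $h_2=|\Cl[2]|$.
Armitage and Fr\"ohlich \cite{af} proved that $g\le2h_2$, so it suffices that
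$h_2\le D/1282$. This is clear if $h$ is odd. In the table \cite{et} of the fields
with $D<500000$, every field of even class number other than $1957$ has
$h\le D/1282$; the first of them has $D=2777$.

Let $D\ge500000$. The residue $4hR_K/\sqrt D$ of $\zeta_K$ is at most
$\frac18\log^2D$ \cite{lou}, and $R_K\ge\frac1{16}\log^2(D/4)$ \cite{cu}. Hence
$h\le.626\sqrt D$. If $h_2\le256$ we are done. Otherwise $h\ge512$, so
$\sqrt D\ge817$ and $h\le.626\sqrt D\le D/1282$.
\end{proof}

\section{Kodaira dimension $-\infty$ and $0$}
In this section $A=\O$. Let $f\ne0$ be $q$-canonical with $q>0$, let
$n=v(\O)\ge q$, and let $\phi$ be the leading term. By Corollary~\ref{first},
$\mult\phi\ge6n-3q\ge3n$. Every exponent $x$ of $f$ satisfies $\tr xm\ge q$ for
$m\in\O_+$, and $\tr xm\ge n$ if $m$ is a totally positive unit.

The fields $49$, $81$, $169$ are generated by a root $\rho$ of
$x^3-ax^2-(a+3)x-1$ with $a=-1,0,1$. The conjugates of $\rho$ are $\rho$,
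$\rho'=-1/(1+\rho)$ and $\rho''$. On the exponents of $\phi$ we use the coordinates
$(X,Y,Z)=(\tr x\rho,\tr x\rho',\tr x\rho'')$, whose sum is $an$. The units
$\rho^2=2+(a+1)\rho+\rho'$ and $(1+\rho)^2$ give
\begin{equation}\label{hex}
n+(a+1)X+Y\ge0,\qquad 2n+(a+3)X+Y\ge0,
\end{equation}
and their conjugates give the cyclic permutations of these inequalities.

\begin{prop}\label{uniruled}
We have $\kappa=-\infty$ for $49$, $81$, $148$, $229^+$ and $257^+$.
\end{prop}

\begin{proof}
In each case we derive a contradiction from the existence of $f$.

\emph{$D=49$.} By \eqref{hex}, $\phi$ is a monomial times a ternary form of degree
$2n$. Its multiplicity cannot reach $3n$.

\emph{$D=81$.} The exponents $(e_1,e_2,e_3)=(n-X,n-Y,n-Z)$ make $\phi$ a ternary
form of degree $3n$. So $\phi$ is a product of $3n$ linear forms, each vanishing at
$(1,1,1)$. Add up the maxima of $3e_1+e_2$, $3e_2+e_3$ and $3e_3+e_1$ on $\phi$. Each
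linear factor contributes at least $7$, but \eqref{hex} bounds the sum by $18n$.

\emph{$D=148$}, with $\alpha^3=\alpha^2+3\alpha-1$. Take $\lambda=\alpha$ and
$\mu=\alpha^2$, and write $\phi=\xi^b\psi$ with $\xi\nmid\psi$. The totally positive
elements $\alpha^2-3\alpha+2$ and $\alpha^2+\alpha$ and the unit
$\alpha^{-2}=10+2\alpha-3\alpha^2$ show that the exponents of $\psi$ satisfy
\[t\ge3s+q-2n,\qquad t\ge q-s,\qquad 3(t+b)\le2s+9n.\]
So $\psi$ has width at most $(138n-36q-36b)/35$. This must be at least $6n-3q-b$,
which gives $69q\ge72n+b$. This is impossible.

\emph{$229^+$}, with $\alpha^3=4\alpha+1$. The totally positive units $\alpha+2$,
$\alpha^2-2\alpha$, $9-2\alpha^2$ and $\alpha^2$ give, on $\phi_{n+k}$,
\[s\ge-n-2k,\qquad t\ge2s+n,\qquad 2t\le8n+9k,\qquad t\ge n.\]
Take $\lambda=\alpha$ and $\mu=\alpha^2$. Then
$\beta_k\le\frac52n+\frac{17}4k-\frac12b_k$ and $b_0\le3n$. By
Proposition~\ref{second}(1), the minimizing $k$ satisfies $k\ge2n$. But
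$8k\le3b_0\le9n$.

\emph{$257^+$}, with $\alpha^3=\alpha^2+4\alpha-3$. The totally positive units
$\alpha+2$, $\alpha^2-3\alpha+2$, $(\alpha-1)^2$, $\alpha^2+\alpha-1$ and $5-\alpha^2$
give, on $\phi_{n+k}$,
\[s\ge-n-2k,\quad t\ge3s-n-2k,\quad t\ge2s-k,\quad s+t\ge2n+k,\quad t\le4n+5k.\]
For $(\lambda,\mu)=(\alpha,\alpha^2)$ we get $3\beta_k\le8n+13k-b_k$. By
Proposition~\ref{second}(1), the minimizing $k$ satisfies $2k+b_k\ge2n$, so
$b_0\ge2n$. For $(\lambda,\mu)=(\alpha^2,\alpha)$ we get
$3\beta'_k\le8n+14k-2b'_k$. Now the minimizing $k$ is at least $n/2$, so
$b'_0\ge4n/3$.

Divide $\phi$ by both of these powers of binomials. An exponent of the quotient
satisfies $t+b_0\le4n$, $t\ge2(s+b_0')$ and $s+t\ge2n$. Hence $3b_0+2b'_0\le8n$, a
contradiction.
\end{proof}

\begin{prop}\label{169}
For $D=169$ we have $\kappa=0$.
\end{prop}

\begin{proof}
The inequalities \eqref{hex} define $nP$, where $P$ is the hexagon of area $17/4$
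whose vertices are the cyclic permutations of $(-1,2,0)$ and
$(-\frac12,0,\frac32)$.

The totally positive elements of trace $1$ in $\dif^{-1}$ are the six lattice
points of $P$. The ideal $x\dif$ is $\O$ for the three vertices, and it is a prime
above $5$ for each permutation of $(1,0,0)$. So $\F_2$ is cut out in $S_4$ by the
vanishing of four coefficients. Corollary~\ref{first}(3) makes the three
coefficients at the primes above $5$ equal. Since $c_1=2/3$, \eqref{S4} gives
$\dim S_4\ge3$. Hence $\F_2\ne0$.

For the upper bound, let $[X,Y,Z]$ be the sum of the monomials whose exponents are
the cyclic permutations of $(X,Y,Z)$. Put
\begin{multline*}
R=15[2,0,0]-10[1,1,0]-10[-1,1,2]+10[-1,2,1]\\-10[-1,3,0]+4[-1,0,3]+[-2,4,0].
\end{multline*}
Let $\sigma_2,\sigma_3$ be the elementary symmetric functions of $X,Y,Z$, and put
$\delta=(X-Y)(Y-Z)(Z-X)$. The cyclic invariants of degree at most $5$ on the plane
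$X+Y+Z=2$ are spanned by $1$, $\sigma_2$, $\sigma_2^2$, $\sigma_3$,
$\sigma_2\sigma_3$, $\delta$ and $\sigma_2\delta$. Each of them sums to zero against
the coefficients of $R$, so $\mult R\ge6$.

The Newton polygon of $R$ is $2P$. Its six edges are primitive, and its only
nontrivial decomposition is into the two triangles formed by alternate edges. If
$R$ factored, the ratios of the coefficients along three alternate edges would
have product $1$. That product is $4^{\pm3}$, so $R$ is irreducible.

A polynomial $\chi$ supported in $nP$ and prime to $R$ satisfies
$6\mult\chi\le17n$, by Bernstein's theorem. Taking $\chi$ in $P$ to be general and
vanishing at $(1,1)$ plays no role here; we only need that for $n>0$ this forces
$\mult\chi<3n$. More precisely, if $\mu_0=\mult R$, then $\mu_0\le6$: otherwise
$R$ and one of its logarithmic derivatives would give
$42\le\mu_0(\mu_0-1)\le34$. So we may divide $\phi$ by $R$ repeatedly, lowering $n$
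by $2$ and the multiplicity by $6$ each time. We find that $\phi$ is a constant
multiple of $R^{n/2}$. Thus $3n\ge6n-3q$, so $n=q$, and $f$ is determined by $\phi$.
Every plurigenus is therefore at most $1$.
\end{proof}

\section{The nonprincipal genus of discriminant $229$}
Let $\alpha^3=4\alpha+1$. Then $(2)=\p_2\p_4$, where $\p_2=(\alpha+1)$ and
$\p_4=(\varpi)$ with $\varpi=\alpha^2+\alpha-1$. Both primes lie in the nonprincipal
genus. By \cite{lo} we have $c_1/\iota=2/3$ and $c_2/\iota=7/9$.

\begin{lem}\label{node}
Every nonzero $f\in M_{2q}$ satisfies $v(\p_2)\le q$.
\end{lem}

\begin{proof}
We find a modular curve that crosses itself at an elliptic point. Realize the
group as the stabilizer of the lattice
$L=\{(x,y)\in\O^2:x\equiv\alpha y\bmod\p_4\}$. Let $\omega=e(1/3)$. The elements of
order $3$ in $\SL_2(\Z)$ that fix $\omega$ and $\omega+1$ preserve $L$. They generate
the subgroup $G$ of index $2$. Its only cusp has width $2$ and corresponds to the
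ideal $2\p_4^{-1}=\p_2$.

Let $T$ be the translation by $1$. The map $(x,y)\mapsto x-\omega y$ identifies $L$
with a prime $\mathfrak P$ of $K(\omega)$ above $\p_4$, and $T^{-1}L$ with
$\bar{\mathfrak P}$. Since $(\alpha^2+\alpha+1)=\p_4^2$, we have
$(\alpha-\omega)=\mathfrak P^2$. So if $b$ is multiplication by
$\varpi/(\alpha-\omega)$, then $Tb$ preserves $L$ and has totally positive
determinant. In the coordinates $(z_i-\omega)/(z_i-\bar\omega)$, the map $b$ is
multiplication by $\zeta_i=(\alpha_i-\bar\omega)/(\alpha_i-\omega)$. The $\zeta_i$ are
distinct, so $1,\zeta,\zeta^{-1}$ is a basis of $\C^3$.

Let $j=\mult f$. Then $f$ also has multiplicity $j$ along the images of the diagonal
under $(Tb)^{\pm1}$. These are the line with direction $\zeta$ through $\omega+1$ and
the line with direction $\zeta^{-1}$ through $\omega$. Take $\lambda=\zeta$ and
$\mu=\zeta^{-1}$, and choose $A+B=j$ with $F_{A,B}\ne0$. This is a form of weight
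$6q+2j$ for $G$. It vanishes to order at least $A$ at $\omega$ and at least $B$ at
$\omega+1$. The valence formula gives $q+j/3\ge v(\p_2)+(A+B)/3$.
\end{proof}

\begin{lem}\label{count}
For $0\le n\le q$ put $j=\max(0,4n-3q)$ and $e=\max(0,10n-9q)$. Then
\[\dim\F_n/\F_{n+1}\le\tfrac73n^2-j^2-\tfrac56e^2+O(q).\]
\end{lem}

\begin{proof}
\emph{The polygons.} Let $P_\fa$ be the polygon $\tr x=\ell(x)=1$ in the model
$\fa$. The areas of these polygons add up to $3c_2/\iota=7/3$. In the model $\p_4$,
the totally positive elements
\[m_1=(5-\alpha^2)/2,\qquad m_2=(\alpha^2-\alpha)/2,\qquad m_3=(\alpha+1)^2/2\]
all have ideal $\p_2$, and $3m_1+2m_2+m_3=8$. The inequalities $\tr xm_i\ge1$ define
a triangle of area $1/3$. In the model $\p_2$, take $\lambda=\alpha^2-1$ and
$\mu=(\alpha^2-\alpha-1)/2$, and write $(s,t)=(\tr x\lambda,\tr x\mu)$. The pentagon
with vertices $(0,0)$, $(\frac83,\frac23)$, $(3,1)$, $(\frac73,\frac53)$, $(1,1)$ has
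area $2$.

All eight vertices are totally positive, and all have $\ell=1$. This is clear for
the integral ones. For each of the other three, $3x$ is a lattice point and
$N(3xm)\ge74/229>(2/3)^3$ for every $m$, so $\tr3xm\ge3$. Comparing areas, we see
that the triangle is $P_{\p_4}$, the pentagon is $P_{\p_2}$, and no other polygon has
positive area. Thus $f\in\F_n$ is determined modulo $\F_{n+1}$ by its two
polynomials $\phi_n$.

\emph{The model $\p_4$.} Take $\lambda=m_1$ and $\mu=m_2$. Then $\phi_{n+k}/(UW)^n$ is
a polynomial whose monomials $W^AU^B$, and hence also its monomials $\xi^A\eta^B$,
satisfy $2A+3B\le2n+8k$. For $k=0$ we also have $A+B\ge j$. This leaves a space of
dimension
\begin{equation}\label{p4}
\tfrac12\bigl(\tfrac23n^2-j^2+\tfrac13e^2\bigr)+O(q).
\end{equation}
Moreover $2b_k+3\beta_k\le2n+8k$. Proposition~\ref{second}(2) now gives
$2k+b_k\ge e$ for all $k$, and $d\ge j+e$. Since $3B\le2n+8k-2b_k$ on $\phi_{n+k}$, it
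follows that $v(4-m_1)\ge(7n+2e)/3$.

\emph{The model $\p_2$.} In the basis chosen above,
\[\frac{4-m_1}{m_3}=5-2\lambda+4\mu,\qquad\frac{4-m_1}{m_2}=8-\lambda-2\mu,\qquad\frac1{m_1}=1+\lambda-\mu.\]
Both choices of $\lambda$ span the line of $\alpha^2$ in $K/\Q$. So $\phi_n$ is
supported in $nP_{\p_2}$ and satisfies these conditions:
\begin{enumerate}
\item[(a)] $s-2t\le(4n-e)/3$ and $s+2t\le(17n-2e)/3$;
\item[(b)] the sum of its terms with $s-t=k$ is divisible by $(UW-1)^{e-2k}$;
\item[(c)] its monomials $\xi^A\eta^B$ satisfy $A+B\ge j$ and $2A+B\ge j+e$.
\end{enumerate}
Such polynomials are sections of a $\Q$-divisor $B(n,j,e)$, linear in $(n,j,e)$, on
a fixed surface. This is a toric surface blown up twice for (b) and twice for (c).
Conditions (a), (b), (c) lower the self-intersection by $e^2/2$, $e^2/2$ and
$j^2+e^2$, so $B(n,j,e)^2=4n^2-j^2-2e^2$.

We claim that $B(n,j,e)$ is nef. Since $0\le e\le j\le n$, it suffices to consider
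$B(1,0,0)$, $B(1,1,0)$ and $B(1,1,1)$. The first is toric. The second is nef because
the pentagon contains a lattice triangle. For the third, put
\begin{multline*}
R=(1-UW)^2-2U^2W+2U^3W(1+W)\\-U^4W^2-2U^5W^2+U^6W^2+U^4W(1-W)^2.
\end{multline*}
Then $R(U,1)=(1-U)^4(1+U)^2$, and $\partial_WR(U,1)$ is divisible by $(1-U)^2$. One
checks that $R$ satisfies (a)--(c) with $n=j=e=2$, and that none of the orders is
higher than required. So its strict transform has class $B(2,2,2)$, of square $4$.
The Newton polygon shows that, if $R$ is reducible, it has the factor $1+U^2W$. This
does not divide the sum $2U^3W(1-U^2W)$ of the terms with $s-2t=1$. So $R$ is
irreducible, and the claim follows.

By Fujita's vanishing theorem and Riemann--Roch, the polynomials $\phi_n$ span a
space of dimension at most $\frac12(4n^2-j^2-2e^2)+O(q)$. Adding \eqref{p4}
completes the proof.
\end{proof}

\begin{prop}\label{229}
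For $229^-$ we have $\kappa=2$.
\end{prop}

\begin{proof}
By Lemma~\ref{node}, a $q$-canonical form is determined by its polynomial $\phi_q$ in
the model $\p_2$. So $\kappa\le2$.

The bound in Lemma~\ref{count}, summed over $n<q$, is
$(\frac79-\frac1{12}-\frac1{36})q^3=\frac23q^3$ up to $O(q^2)$. This is exactly the main
term of $\dim M_{2q}$. At $n=q$ the main term of the bound is $\frac12q^2$. Hence
\[\dim\F_{\lceil(1-\epsilon)q\rceil}\ge\bigl(\tfrac12\epsilon-O(\epsilon^2)\bigr)q^3-O(q^2).\]
So, on a smooth toroidal model with boundary $\partial$, the volume of
$K+\epsilon\partial$ is at least a positive constant times $\epsilon$. In particular
$K$ is pseudoeffective, and there is a minimal model $Y$ with $K_Y$ semiample
\cite{ko}. For a suitable ample $L$, that volume is at most
$(K_Y+\epsilon L)^3=O(\epsilon^{3-\kappa})$. Therefore $\kappa\ge2$.
\end{proof}

\section{Discriminant $316$}
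Let $\alpha^3=\alpha^2+4\alpha-2$. The narrow class number is $1$, and
$(2)=\p\rr^2$ with $\p=(\alpha-1)$ and $\rr=(\alpha)$. The table lists, for several
models $\fa$, some elements $m\in(\fa^{-1})_+$ together with the ideals $m\fa$.
\[
\begin{array}{c|l}
\p\rr&m_1=1+\frac\alpha2\ [\O],\quad m_2=3-\frac{\alpha^2}2\ [\rr^2],\quad m_3=\frac{\alpha^2-3\alpha+2}2\ [\p],\quad m_4=\frac{\alpha^2}2\ [\rr],\\[3pt]
&m_5=\frac{\alpha^2-2\alpha+2}2\ [\rr^4],\quad m_6=\frac{\alpha^2-\alpha+2}2\ [\p^5],\quad m_7=3-\alpha\ [\p^4\rr]\\[3pt]\hline
\rr^2&\frac{\alpha^2+\alpha}2\ [\p\rr],\quad\frac{\alpha^2-\alpha+2}2\ [\p^4\rr],\quad\frac{3-\alpha}2\ [\p^2],\quad\frac{9+\alpha-2\alpha^2}2\ [\O]\\[3pt]\hline
\p^2&\frac{\alpha^2-2\alpha+2}4\ [\rr],\quad\frac{\alpha^2+2\alpha+2}4\ [\rr^2],\quad\frac{14+2\alpha-3\alpha^2}4\ [\O]\\[3pt]\hline
\rr&\frac{\alpha^2+\alpha}2\ [\p],\quad\frac{\alpha^2-3\alpha+2}2\ [\O],\quad\frac{6+\alpha-\alpha^2}2\ [\p^2],\quad6-\alpha^2\ [\rr^4]\\[3pt]\hline
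\O&2\alpha^2+3\alpha-1\ [\p],\quad\alpha^2\ [\rr^2],\quad\alpha+2\ [\rr]
\end{array}
\]
For a nonzero form $f$ of any even weight, with $q$ as in Section~3, abbreviate
$v(\O),v(\p),v(\rr)$ to $v_1,v_\p,v_\rr$. Put $X=v(\p\rr)$, $Y=v(\rr^2)$, $Z=v(\p^2)$,
and
\begin{gather*}
\Sigma=X+v_\rr+2v_\p,\qquad J=3v_1+3Z+\Sigma-9q,\\
j_1=2Y+2v_\p-3q,\qquad j_2=2X+2v_\rr-3q.
\end{gather*}

\begin{prop}\label{lp}
Every nonzero form satisfies
\begin{align}
2Z-X-Y&\ge4v_1+2v_\p+3v_\rr-9q,\label{iZ}\\
2X-Y-Z&\ge2v_1+v_\p+3v_\rr-6q,\label{iX}\\
2Y-X-Z&\ge2v_1+5v_\p+2v_\rr-9q.\label{iY}
\end{align}
In particular $v_1+v_\p+v_\rr\le3q$.
\end{prop}

\begin{proof}
The last statement is the sum of the three inequalities.

\emph{The curve for $\Gamma_0(4)$.} In the model $\rr^4$ take
$\lambda=m_3/m_5=(3-\alpha)/4$ and $\mu=1/m_5$. Since $3m_5=1+m_4+2m_3$, the monomials
$Q^N\xi^A\eta^B$ of $f/U^{v_\p}W^X$ satisfy $A+2B\le3N-\Sigma$.

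The three cusps of $\Gamma_0(4)$ correspond to the ideals $\rr^4$, $\p^2$ and $\O$.
For the last one, note that the ideal of a cusp is the content of $\gamma-1$ as an
endomorphism of the lattice, where $\gamma$ is the unipotent generator of the
stabilizer; here $\gamma-1=\begin{psmallmatrix}-2&1\\-4&2\end{psmallmatrix}$.

By \eqref{init}, the coefficient of the monomial with $2A+B=d$ and $A$ maximal is a
modular form of weight $6q+2(A+B)$. If $N$ is its order at $\infty$, the valence
formula gives $3q+A+B\ge N+Z+v_1$. With $A+2B\le3N-\Sigma$ this yields $d\ge J$.

So every monomial satisfies $2A+B\ge J$, and therefore $3N\ge\Sigma+J/2$ and
$3B\le6N-2\Sigma-J$. Since $m_6/m_5=2-\lambda$, we obtain
\begin{equation}\label{aux}
3v(\rr^4)\ge\Sigma+J/2,\qquad v(\p^5)\ge v_1+v_\p+v_\rr+X+Z-3q.
\end{equation}

\emph{Proof of \eqref{iZ}.} In the model $\p^2$ take $\lambda=\alpha$, which spans the
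same line in $K/\Q$ as before, and $\mu=(\alpha^2-2\alpha+2)/4$. The elements in the
table are $\mu$, $\lambda+\mu$ and $5-\lambda-3\mu$. So, up to a monomial, the leading
term is a linear combination of the products
\begin{equation}\label{conics}
(W/U+U-2)^A(U-1)^B,\qquad 2A+B\le5Z-2v_\rr-Y-v_1.
\end{equation}
Giving $\xi$ weight $2$ and $\eta$ weight $1$, these have linearly independent initial
forms of weight $2A+B$. Hence $J\le d\le5Z-2v_\rr-Y-v_1$, which is \eqref{iZ}.

\emph{Proof of \eqref{iX}.} In the model $\p\rr$ take $\lambda=m_1$ and $\mu=m_2$. We
have $m_1+m_2+m_6=5$. Applying \eqref{bern} to a general line through $(1,1)$, and
using Corollary~\ref{first}(2), we get $j_2\le5X-v_1-Y-v(\p^5)$. Now use \eqref{aux}.

\emph{Proof of \eqref{iY}.} Keep this model and put $\sigma=3v_1+Y+v_\p$. Since
$3m_1+m_2+m_3=7$, the monomials $Q^N\xi^A\eta^B$ of $f/U^{v_1}W^Y$ satisfy
$A+3B\le7N-\sigma$. This inequality is preserved when we pass to the variable $\xi'$
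of Lemma~\ref{subst}. The least monomial also satisfies $A+B\ge2N+2v_\rr-3q$, and
hence $N+2A\ge\sigma+6v_\rr-9q$. By the choice of ordering, the last inequality holds
for all monomials. So they all satisfy
\[3(5N-2B)\ge N+2A+2\sigma\ge3\sigma+6v_\rr-9q.\]
This bound on $5N-2B$ is preserved when we return to $\xi$. As $m_7=5-2m_1$, we
conclude that
\begin{equation}\label{aux2}
v(\p^4\rr)\ge v_1+v_\p+2v_\rr+Y-3q.
\end{equation}

In the model $\rr^2$ take $\lambda=(\alpha-1)/2$ and $\mu=(\alpha^2-1)/2$. The four
elements in the table have sum $7$. Their classes are $(1,1)$, $(-1,1)$, $(-1,0)$,
$(1,-2)$, which are the normals of the pencil
\begin{equation}\label{nodal}
c\,(U+U^{-1}-2)+c'(U^{-1}+W^{-1}+UW-3).
\end{equation}
This pencil has no fixed component and has a double point at $(1,1)$. So \eqref{bern}
gives $2j_1\le7Y-X-v(\p^4\rr)-Z-v_1$. With \eqref{aux2} this is \eqref{iY}.
\end{proof}

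Call $f$ \emph{tight} if $v_1+v_\p+v_\rr=3q$. For a tight form,
\eqref{iZ}--\eqref{iY} are equalities, and $J$, $j_1$, $j_2$ equal $d$,
$\mult f_{\rr^2}$, $\mult f_{\p\rr}$ respectively. All factors of a tight form are
tight. A $q$-canonical form is tight, with
\[v_1=v_\p=v_\rr=q,\qquad X=Y=Z=q+r,\qquad J=q+4r,\qquad j_1=j_2=q+2r\]
for some $r=r(f)\ge0$. By \eqref{conics}, the $q$-canonical forms modulo those with
$r>0$ form a space of dimension at most $q/2+1$.

\begin{lem}\label{pencil}
The bicanonical forms make up a space $\Lambda$ of dimension $2$, and its nonzero
members have $r=0$. Up to monomials, their leading terms in the models $\p^2$,
$\rr^2$ and $\p\rr$ are the pencils
\[c\,(W/U+U-2)+c'\eta^2,\qquad\text{\eqref{nodal}},\qquad\xi(c\,\xi+c'\eta).\]
\end{lem}

\begin{proof}
There are nine totally positive elements of trace $1$ in $\dif^{-1}$. Their
coordinates $(s,t)$ and ideals $x\dif$ are
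\begin{gather*}
(0,1),(2,5):\O,\quad(1,2):\p,\quad(1,4):\p^3,\quad(-1,3):\rr^2,\quad(1,3):\rr^3,\\
(0,4):\p\rr,\quad(0,2):\p^2\rr,\quad(0,3):\text{a prime of norm }11.
\end{gather*}
These ideals have ten divisors in all, so $\Lambda$ is cut out in $S_4$ by ten
conditions. Corollary~\ref{first}(3) gives two relations among them. They are
independent, as the coefficients at $(0,3)$ and $(1,4)$ show. Since $c_1=8/3$,
\eqref{S4} gives $\dim S_4\ge10$. So $\dim\Lambda\ge2$.

Suppose that $q=2$ and $r\ge1$. Let $n_1,\dots,n_4$ be the elements listed for the
model $\rr$. Then $n_1+n_2+2n_3=7$ and $n_4=n_2+3n_3-4$. Take $\lambda=n_2$ and
$\mu=n_3$. The monomials $\xi^A\eta^B$ of $\phi/U^2W^Z$ satisfy $2A+B\le10-2Z\le4$ and
$A+B\ge j_2\ge4$. So $Z=3$ and $\phi$ is a multiple of $U^2W^3\eta^4$. Its term
$U^2W^3$ has $\tr xn_4=3$, whereas $v(\rr^4)\ge4$ by \eqref{aux}. Thus $r=0$.

It follows that $\Lambda$ injects into the space of possible leading terms in each of
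the three models. By \eqref{aux} and \eqref{aux2} we have
$v(\p^5),v(\p^4\rr)\ge4$. With these bounds, the inequalities in the proof of
Proposition~\ref{lp} leave exactly the stated pencils.
\end{proof}

We need to factor modular forms. By Freitag \cite{fr}, in dimension at least $3$ every
effective divisor on $\Gamma_\O\backslash\HH^3$ has a multiple that is the divisor of a
modular form, of not necessarily parallel weight. So a form is a product of
\emph{prime factors}: holomorphic functions on $\HH^3$ that cut out prime divisors of
the quotient and have a power that is a modular form. The invariants above extend
additively to these factors. The Fourier exponents of a factor lie in one coset of
$\hat M$. Hence $\sum c_iv(m_i)$ is an integer whenever $\sum c_im_i=0$ with
$c_i\in\Z$.

Put $\delta=3j_1-(9Y-3Z-2X-v_1)$. For a pluricanonical form, $\delta=2r$.

\begin{lem}\label{delta}
Let $g$ be a prime factor of a pluricanonical form, and suppose that $\delta(g)>0$. Then
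the leading term of $g$ in the model $\rr^2$ is divisible by $W-1$, and $g$ divides no
nonzero member of $\Lambda$.
\end{lem}

\begin{proof}
In the model $\rr^2$ we have the relation
\[3\cdot\tfrac{3-\alpha}2+2\cdot\tfrac{\alpha^2+\alpha}2+\tfrac{9+\alpha-2\alpha^2}2=9.\]
It shows that $\delta$ is an integer, and that the leading term has width at most
$(9Y-3Z-2X-v_1)/3<j_1$. This proves the first claim.

The elements listed for the model $\O$ show that $I=7v_1+v_\p-3v_\rr-2Y$ is an integer.
From the equalities \eqref{iZ}--\eqref{iY} we obtain, by linear algebra,
\begin{gather*}
16\delta=7J+3j_1-j_2-9q,\qquad 2I+19\delta=11J+j_1-6j_2,\\
64v_\rr=57q-7J-3j_1+17j_2.
\end{gather*}
If $g$ divides a member of $\Lambda$, then $J,j_1,j_2\in\{0,1,2\}$ and $q>0$. The first
identity forces $\delta=1$ and $J=2$. The second gives $j_1=1$. The first then gives
$j_2=0$ and $q=1/9$. Now the third gives $v_\rr<0$, which is impossible.
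\end{proof}

\begin{prop}\label{316}
For $D=316$ we have $\kappa=1$.
\end{prop}

\begin{proof}
Lemma~\ref{pencil} gives $\kappa\ge1$. Since $v_1=q$ for every $q$-canonical form,
$\kappa\le2$. Suppose that $\kappa=2$.

Let $\pi$ be the Iitaka fibration of a good minimal model \cite{ko}. Its base $T$ is a
normal surface with log terminal singularities \cite{am}, so $T$ is $\Q$-factorial. The
pluricanonical forms are the sections of the multiples of an ample $\Q$-divisor on $T$.
Let $D_X,D_Y,D_Z$ be the boundary divisors for $\p\rr,\rr^2,\p^2$, and let $f_0,f_1$ be a
basis of $\Lambda$. By Lemma~\ref{pencil}, all three divisors map onto the same curve
$C\subset T$, cut out by the forms with $r>0$, and $f_0/f_1$ is nonconstant on $C$.

\emph{There is another divisor over $C$.} The curve $W=1$ on $D_Y$ is a component of the
member $c=-c'$ of \eqref{nodal}. So $\pi$ is defined at its general point and contracts it
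to a point $t_0\in C$. As $T$ is $\Q$-factorial, there is a pluricanonical form $f$ whose
divisor on $T$ is $eC+C'$ with $e>0$ and $t_0\notin C'$. Then $\delta(f)=2r(f)>0$, so $f$
has a prime factor $g$ with $\delta(g)>0$. Let $V$ be the divisor of $g$.

By Lemma~\ref{delta}, $V$ lies in no member of $\Lambda$. So it is not in the stable base
locus of the canonical class, and it is not contracted to a point of $T$. Its image is
thus a component of $C+C'$. By the same lemma, this image contains $t_0$. Hence
$\pi(V)=C$.

\emph{The fibres over $C$ leave no room for $V$.} Let $S$ be the zero set of a general
member of $\Lambda$. Let $N_X,N_Y,N_Z$ be the moving curves in which it meets
$D_X,D_Y,D_Z$; each is contracted by $\pi$. We examine $S$ in toric charts at the cusp.
The relevant edges of the three Newton polygons have length $1$. So $N_Y$ meets $N_X$ and
$N_Z$ at two different points, and $S$ is smooth at both.

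Let $B$ be the curve for $\Gamma_0(4)$ used above. It lies in $S$. It meets $N_Z$ at the
point $(1,1)$ of $D_Z$, where $S$ is smooth with an equation $w=O(u^2)$. On $S$, the form
$f_1$ vanishes along $B$ to order exactly $2$, whereas a $q$-canonical form with $r>0$
vanishes to order at least $J>q$. So $B$ maps into $C$, and hence to a point.

Next consider the cone spanned by $1,m_4,m_3$ in the model $\p\rr$. It defines a point of
type $\frac13(1,1,2)$, with coordinates $x_1,x_2,x_3$ on the triple cover. Both $m_5$ and
$m_6$ are interior to the cone, so $B$ and $N_X$ pass through this point. The monomial $UW$
of $\xi(c\,\xi+c'\eta)$ corresponds to $(x_1x_2x_3)^2x_2$. So the equation of $S$ contains
the linear term $x_2$, and $S$ has an $A_2$ singularity there.

A smooth model $\tilde S$ of the component of $S$ containing these curves has Kodaira
dimension $1$, and $\pi$ induces its elliptic fibration. The two curves that resolve the
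$A_2$ point have canonical degree $0$, so they are contracted by $\pi$ too. We have found a
cycle of curves in one fibre of $\tilde S$, running through $N_Z$, $B$, the $A_2$ chain,
$N_X$ and $N_Y$.

A fibre containing a cycle is a blow-up of a fibre of type ${}_mI_n$, and its components
off the cycle are exceptional. Our fibre lies over a general point of $C$. It therefore
contains a curve through a general point of $V$, and this curve is off the cycle. Take
$\tilde S$ in a general fibre of $f_0/f_1$ on a smooth model of the threefold. Then
pluricanonical forms of the threefold restrict to pluricanonical forms of $\tilde S$, so
they all vanish on that curve. Thus $V$ is in the stable base locus, a contradiction.
\end{proof}

\section{Future work}
Theorem~\ref{main} implies that all finite covers of the threefolds outside the eight
exceptional cases are of general type. A few groups $\Gamma_0(I)$ over the exceptional
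fields are left undecided in \cite{lo}, and we have not treated them. Lemma~\ref{coords}
has an evident analogue in every degree, so the method may also apply to fourfolds. It
would also be interesting to find equations for the threefolds $169$, $316$ and $229^-$.

\begin{thebibliography}{99}
\bibitem{am} F. Ambro, The moduli b-divisor of an lc-trivial fibration, \emph{Compos. Math.} 141 (2005), 385--403.
\bibitem{af} J. V. Armitage and A. Fr\"ohlich, Classnumbers and unit signatures, \emph{Mathematika} 14 (1967), 94--98.
\bibitem{bg} L. A. Borisov and P. E. Gunnells, On Hilbert modular threefolds of discriminant 49, arXiv:1108.1820.
\bibitem{bp} J. I. Burgos Gil and A. Pacetti, Hecke and Sturm bounds for Hilbert modular forms over real quadratic fields, arXiv:1310.6991.
\bibitem{cu} T. W. Cusick, Lower bounds for regulators, in \emph{Number Theory, Noordwijkerhout 1983}, Lecture Notes in Math. 1068, Springer, 1984, 63--73.
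\bibitem{du} M. Dumnicki, Cutting diagram method for systems of plane curves with base points, \emph{Ann. Polon. Math.} 90 (2007), 131--143.
\bibitem{ez} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.
\bibitem{et} V. Ennola and R. Turunen, On totally real cubic fields, \emph{Math. Comp.} 44 (1985), 495--518.
\bibitem{fr} E. Freitag, Automorphy factors of Hilbert's modular group, in \emph{Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973)}, Oxford Univ. Press, 1975, 9--19.
\bibitem{vdg} G. van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.
\bibitem{gr1} H. G. Grundman, On the classification of Hilbert modular threefolds, \emph{Manuscripta Math.} 72 (1991), 297--305.
\bibitem{gr2} H. G. Grundman, Defects of cusp singularities and the classification of Hilbert modular threefolds, \emph{Math. Ann.} 292 (1992), 1--12.
\bibitem{gl} H. G. Grundman and L. E. Lippincott, Hilbert modular threefolds of arithmetic genus one, \emph{J. Number Theory} 95 (2002), 72--76.
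\bibitem{kn} F. W. Kn\"oller, Beispiele dreidimensionaler Hilbertscher Modulmannigfaltigkeiten von allgemeinem Typ, \emph{Manuscripta Math.} 37 (1982), 135--161.
\bibitem{ko} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211 (1992).
\bibitem{lo} A. Logan, The Kodaira dimension of Hilbert modular threefolds, arXiv:2501.15719, version of April 2026.
\bibitem{lou} S. Louboutin, Explicit upper bounds for residues of Dedekind zeta functions and values of $L$-functions at $s=1$, and explicit lower bounds for relative class numbers of CM-fields, \emph{Canad. J. Math.} 53 (2001), 1194--1222.
\bibitem{sh} H. Shimizu, On discontinuous groups operating on the product of the upper half planes, \emph{Ann. of Math.} 77 (1963), 33--71.
\bibitem{tv} E. Thomas and A. T. Vasquez, On the resolution of cusp singularities and the Shintani decomposition in totally real cubic number fields, \emph{Math. Ann.} 247 (1980), 1--20.
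\bibitem{ts} S. Tsuyumine, On the Kodaira dimensions of Hilbert modular varieties, \emph{Invent. Math.} 80 (1985), 269--281.
\end{thebibliography}
\end{document}
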